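\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
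\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\kk}{\mathbf{k}}

\begin{document}

\title[Stability conditions and $A_m$-local systems]{Stability conditions for Calabi--Yau categories of $A_m$-local systems on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stability Conditions, $t$-structures, Calabi--Yau Categories, Quivers with Potential, Cluster Varieties}

\begin{abstract}
We describe all bounded $t$-structures and all Bridgeland stability conditions on the $3d$ Calabi--Yau category of a quiver with potential whose Jacobian algebra is finite-dimensional. This covers the quivers $Q_{\mathcal T,m}$ of $PGL_{m+1}$-local systems on a punctured surface, in every rank and with any non-degenerate potential.

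Let $G$ be the group of autoequivalences acting trivially on the cluster category. The first result says that every bounded heart is moved by a unique element of $G$ to a tilt of the standard heart. The second gives a fundamental domain for $G$ in the whole stability manifold. It is an explicit subset of $\mathbb C^n$, whose dense open part is a family of convex cones over the tropical cluster variety. In particular, all connected components of the stability manifold are isomorphic.

For $m=1$ it follows that, up to autoequivalence, the quadratic differentials of Bridgeland and Smith account for every stability condition. For $m\geq2$ and large surfaces we find open sets of stability conditions whose phases are dense in the circle, so that no rotation of them has a heart of finite length. For the once-punctured torus we show that there are infinitely many components.
\end{abstract}

\maketitle

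\section{Introduction.}

\subsection{Motivation.}
A quiver with potential $(Q,W)$ determines a triangulated category $\cD(Q,W)$ with the $3d$ Calabi--Yau property \cite{G06}. A basic family of examples comes from the quivers $Q_{\TT,m}$ that Fock and Goncharov attach to the group $PGL_{m+1}$ and an ideal triangulation $\TT$ of a punctured surface \cite{FG06}. Goncharov proposed the resulting categories as combinatorial models of Fukaya categories \cite{G17}. Abrikosov studied the potentials on these quivers and constructed the relevant open threefolds \cite{A18}. In positive genus, Smith embedded $\cD(Q_{\TT,m},W)$ in the Fukaya category of such a threefold for suitable $W$ \cite{S21}.

Much of the interest of these categories lies in their stability conditions, whose stable objects should be the BPS states of theories of class $\mathcal S$. For $m=1$, Bridgeland and Smith identified one connected component of the space of stability conditions, modulo autoequivalences, with a moduli space of quadratic differentials \cite{BS15}. This leaves two questions. What lies outside that component? And what is the space of stability conditions when $m\geq 2$?

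\medskip
The method of \cite{BS15} uses the fact that a generic stability condition has a heart of finite length, so that the component is assembled from cells labelled by clusters. This is a feature of very special quivers, since the cones of clusters are rarely dense (see \cite{Y26}). The Hitchin base cannot give the whole answer in higher rank either: even when the curve is allowed to vary, its dimension is too small. For the approach to the Hitchin base through spectral networks, see \cite{HKS24,KT26}.

In this paper we answer both questions up to autoequivalence, by an algebraic argument that does not need hearts of finite length. It applies to every quiver with potential whose Jacobian algebra is finite-dimensional.

\subsection{Bounded $t$-structures on $\cD(Q,W)$.}
We introduce just enough notation to state the results; details are in Section~\ref{background}. Let $Q$ have $n$ vertices, let $\Gamma$ be the completed Ginzburg algebra of $(Q,W)$, and let $J=H^0(\Gamma)$ be the Jacobian algebra. We assume that $(Q,W)$ is \emph{Jacobi-finite}, that is, $\dim J<\infty$.

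The category $\cD=\cD(Q,W)$ consists of dg $\Gamma$-modules with finite-dimensional total cohomology. It has a standard heart $\cH$, the category of finite-dimensional $J$-modules. It is contained in the category $\per\Gamma$ of perfect modules, and the quotient $\cC=\per\Gamma/\cD$ is the \emph{cluster category}. Let
$$
G=\{\text{autoequivalences of $\per\Gamma$ that induce the identity of $\cC$}\}.
$$
This group acts on $\cD$ and contains the twists along all spherical objects of $\cD$.

Each torsion pair $(\sT,\sF)$ in $\cH$ gives a new heart $\langle \sF[1],\sT\rangle$, called a \emph{tilt} of $\cH$. Our first result is that these are all the hearts there are, up to the action of $G$.

\begin{theorem}\label{mainA}
Let $(Q,W)$ be Jacobi-finite and let $\cA$ be the heart of any bounded $t$-structure on $\cD$. There is a unique $\Phi\in G$ such that $\Phi^{-1}(\cA)$ is a tilt of $\cH$. Thus there is a bijection
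$$
G\times\{\text{torsion pairs in }\cH\}\longrightarrow\{\text{bounded $t$-structures on }\cD\}.
$$
\end{theorem}

Complete classifications were known in situations where every heart has finite length, such as Dynkin quivers \cite{AMY19} and threefold flops \cite{HW22}. For more general quivers, King and Qiu \cite{KQ15} and Keller and Nicol\'as (see \cite{K12}) treated the hearts reachable from $\cH$ by finitely many simple tilts.

The proof develops an idea of Amiot \cite{Am09}, who showed that every object of $\cC$ has a unique lift to a two-term complex in $\per\Gamma$. We show that every bounded $t$-structure determines such lifts, and that the lift of $\Gamma$ is always the image of $\Gamma$ under an element of $G$.

\subsection{The space of stability conditions $\Stab(\cD)$.}
We identify $\RR^n$ with the space of linear functions of dimension vectors, and write a central charge as $Z=v+ix$ with $v,x\in\RR^n$. A module $M\in\cH$ is \emph{$x$-semistable} if $x(M)=0$ and $x(N)\leq0$ for all submodules $N\subset M$ \cite{Ki94}.

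\begin{definition}\label{posdef}
We say that $v$ is \textbf{positive at} $x$ if there are $c>0$ and a neighbourhood $O$ of $x$ such that
$$
v(M)\geq c\dim M\quad\text{whenever $M$ is $x'$-semistable for some $x'\in O$.}
$$
Define two subsets of $\CC^n$:
\begin{align*}
\Omega^\circ&=\{v+ix \mid v\text{ is positive at }x\},\\
\Omega&=\{Z\mid e^{-i\pi\theta}Z\in\Omega^\circ\text{ for all sufficiently small }\theta>0\}.
\end{align*}
\end{definition}

The vectors positive at $x$ form an open convex cone containing $(1,\dots,1)$. Hence $\Omega^\circ$ is contractible; it is also open. If no nonzero module is semistable near $x$, as happens inside the cone of a cluster, then every $v$ is positive at $x$.

A stability condition is a pair $\sigma=(Z,\cP)$, where $\cP(\phi)$ is the category of semistable objects of phase $\phi$. Consider the subsets
$$
U=\{\sigma\mid \cH\subset\cP(-1,1]\},\qquad U^\circ=\{\sigma\mid \cH\subset\cP(-1,1)\}
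$$
of $\Stab(\cD)$. The second is the set of ``nearby'' stability conditions that Bridgeland introduced in connection with scattering diagrams \cite{B17}. We stress that $\Stab(\cD)$ always denotes the entire space, with all of its components.

\begin{theorem}\label{mainB}
Let $(Q,W)$ be Jacobi-finite.
\begin{enumerate}[label=(\alph*)]
\item $\Stab(\cD)$ is the disjoint union of the sets $\Phi(U)$, $\Phi\in G$.
\item The central charge defines a bijection $U\to\Omega$ and a biholomorphism $U^\circ\to\Omega^\circ$.
\item The quotient $\Stab(\cD)/G$ is a connected complex manifold containing $\Omega^\circ$ as a dense open subset, and $\Stab(\cD)$ is a covering of it with group $G$. In particular, $G$ permutes the connected components of $\Stab(\cD)$ transitively.
\end{enumerate}
\end{theorem}

Proposition~\ref{gluing} describes the passage from one translate of $U$ to the next, and gives generators for the stabilizer of a component. The role of Definition~\ref{posdef} is similar to that of the Dr\'ezet--Le Potier curve in the description of geometric stability conditions on local $\mathbb P^2$ \cite{BM11}.

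As a consequence, one quiver computes the semistable objects of every stability condition, one phase at a time.

\begin{corollary}\label{king}
For every $\sigma\in\Stab(\cD)$ and every $\theta$ outside a closed discrete subset of $\RR$, there are $\Phi\in G$ and $x\in\RR^n$ such that $\Phi^{-1}\cP(\theta)$ is the category of $x$-semistable $J$-modules.
\end{corollary}

\subsection{Categories of $A_m$-local systems.}
Let $\SSS$ be a closed surface of genus $g$ with $d$ punctures. As in \cite{A18}, we assume that $d\geq3$ if $g>0$ and $d\geq4$ if $g=0$, and we take a triangulation $\TT$ without loops whose vertices have valence at least three. The real tropical points of the cluster $\mathcal X$-variety of $Q_{\TT,m}$ form the space $\mathcal X_{m,\SSS}(\RR^t)$ of higher laminations \cite{FG06}.

\begin{theorem}\label{mainC}
Let $m\geq1$, let $W$ be a non-degenerate potential on $Q_{\TT,m}$, and put $\cD=\cD(Q_{\TT,m},W)$.
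\begin{enumerate}[label=(\alph*)]
\item Theorems \ref{mainA} and \ref{mainB} hold for $\cD$, with $n=m(m+2)(2g-2+d)$.
\item The projection $v+ix\mapsto x$ of $\Omega$ defines a surjection $\Stab(\cD)/G\to\mathcal X_{m,\SSS}(\RR^t)$ that does not depend on the triangulation, or more generally on the seed.
\item If $m\geq2$ and $2g-2+d\geq9$, there is a nonempty open set of stability conditions whose semistable objects have phases dense in $\RR$. For these, none of the hearts $\cP(\theta,\theta+1]$ has finite length.
\end{enumerate}
\end{theorem}

The lamination in (b) plays the part of the horizontal foliation of a quadratic differential. Part (c) shows that in higher rank the stability manifold cannot be recovered from hearts of finite length, even after rotating and taking closures. We have not tried to optimize the bound in it. Density of phases in an arc, for Kronecker quivers, appears in \cite{DHKK14}.

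In rank one the potentials of Labardini-Fragoso \cite{L09} are Jacobi-finite by \cite{La12}, and Theorem~\ref{mainB}(c) gives the following.

\begin{corollary}
Let $m=1$, assume $d\geq6$ if $g=0$, and let $W$ be the potential used in \cite{BS15}. Every stability condition on $\cD(Q_{\TT,1},W)$ is carried by an autoequivalence into the component that Bridgeland and Smith describe by quadratic differentials.
\end{corollary}

The autoequivalences in Theorem~\ref{mainB} can really move components.

\begin{proposition}\label{torus}
For the quiver with potential of the once-punctured torus, $\Stab(\cD)$ has infinitely many connected components.
\end{proposition}

We do not determine the number of components for the surfaces of Theorem~\ref{mainC}; it is the index in $G$ of the subgroup described in Proposition~\ref{gluing}. Nor do we construct the embedding of the Hitchin base into $\Stab(\cD)$ conjectured in \cite{G17}.

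\section{Categories of quivers with potential.}\label{background}

\subsection{Ginzburg algebra and cluster category.}
Fix an algebraically closed field $\kk$ of characteristic zero and a Jacobi-finite quiver with potential $(Q,W)$. For potentials, their mutations and non-degeneracy we refer to \cite{DWZ08}.

The dg algebra $\Gamma$ lives in degrees $\leq0$. It is the direct sum of modules $\Gamma_j$ indexed by the vertices, and $\Hom(\Gamma,X[p])=H^p(X)$. We write $S_j$ for the simple $J$-modules and $I_j$ for their injective hulls. The classes $[S_j]$ form a basis of $K_0(\cD)=\ZZ^n$. Our convention is that $J$-modules are representations of $Q$, so arrows $j\to k$ contribute to $\Ext^1(S_j,S_k)$. Let $\pi:\per\Gamma\to\cC$ be the quotient functor.

We use the following facts from \cite[Section 2]{Am09}; for the completed algebra see the appendix to \cite{KY11}.

\begin{theorem}\label{facts}
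\begin{enumerate}[label=(\roman*)]
\item $\cD\subset\per\Gamma$, and there is a functorial isomorphism
\begin{equation}\label{CY}
\Hom(M,X)^*\simeq\Hom(X,M[3]),\qquad M\in\cD,\ X\in\per\Gamma.
\end{equation}
\item For $X\in\per\Gamma$, each $H^p(X)$ is finite-dimensional. Hence the standard truncations satisfy $\tau_{>p}X\in\cD$ and $\tau_{\leq p}X\in\per\Gamma$.
\item $\cC$ is a Krull--Schmidt category and $\Hom_\cC(\pi\Gamma,\pi\Gamma[1])=0$. Every object of $\cC$ is isomorphic to the image of the cone of a morphism between objects of $\add\Gamma$.
\end{enumerate}
\end{theorem}

All these categories carry their natural dg enhancements. Functors are understood as dg quasi-functors and are considered up to isomorphism \cite{T07}. Thus $G$ is the group of autoequivalences $\Phi$ of $\per\Gamma$ with $\pi\Phi\simeq\pi$. They preserve $\cD$, the kernel of $\pi$. If $M\in\cD$ is spherical, then the twist \cite{ST01}
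$$
\Tw_M(X)=\operatorname{Cone}\big(\RHom(M,X)\otimes M\to X\big)
$$
belongs to $G$, because $\RHom(M,X)$ is finite-dimensional by \eqref{CY}.

We need two standard properties of dg algebras, both understood up to homotopy.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} A functor from $\per\Gamma$ to an idempotent complete pretriangulated dg category is the same as an object $X$ of that category together with a morphism of dg algebras $\Gamma\to\REnd(X)$.
\item\label{D2} Since $\Gamma$ lives in degrees $\leq0$, a morphism of dg algebras $\Gamma\to B$ factors uniquely through $\tau_{\leq0}B$.
\end{enumerate}

\subsection{Hearts and tilts.}
By a \emph{heart} we always mean the heart of a bounded $t$-structure on $\cD$. For a heart $\cA$, let $\cD_\cA^{\leq p}$ and $\cD_\cA^{\geq p}$ consist of the objects whose $\cA$-cohomology lies in degrees $\leq p$ and $\geq p$.

The $\cA$-cohomology of the finitely many objects $S_j$ lies in some interval $[-N,N]$. Taking extensions and then orthogonal complements, we get
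\begin{equation}\label{bounded}
\cD_\cH^{\leq-N}\subset\cD_\cA^{\leq0}\subset\cD_\cH^{\leq N},\qquad
\cD_\cH^{\geq N}\subset\cD_\cA^{\geq0}\subset\cD_\cH^{\geq-N}.
\end{equation}

The tilt of $\cH$ at a torsion pair $(\sT,\sF)$ consists of the objects $E$ with $H^{-1}(E)\in\sF$, $H^0(E)\in\sT$ and no other cohomology \cite{HRS96}. By \cite[Lemma 1.1.2]{P07}, the following are equivalent for a heart $\cA$:
\begin{itemize}
\item $\cA$ is a tilt of $\cH$;
\item $H^p(E)=0$ for all $E\in\cA$ and $p\neq-1,0$;
\item $\cD_\cH^{\leq-1}\subset\cD_\cA^{\leq0}\subset\cD_\cH^{\leq0}$;
\item the $\cA$-cohomology of every module lies in degrees $0$ and $1$.
\end{itemize}
The torsion pair is then recovered as $\sT=\cH\cap\cA$ and $\sF=\cH\cap\cA[-1]$.

\subsection{Stability conditions.}
We follow \cite{B07}. For an interval $I$, the category $\cP(I)$ consists of the objects whose Harder--Narasimhan (HN) factors have phases in $I$. The heart of $\sigma=(Z,\cP)$ is $\cP(0,1]$. Let $\|E\|$ be the $\ell^1$-norm of $[E]\in\ZZ^n$, so that $\|M\|=\dim M$ for a module. All stability conditions are required to have the \emph{support property}: for some $c>0$,
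\begin{equation}\label{support}
|Z(E)|\geq c\|E\|\quad\text{for all semistable }E.
\end{equation}

\begin{theorem}[\cite{B07}, see also \cite{Ba19}]\label{deform}
The central charge $\Stab(\cD)\to\CC^n$ is a local homeomorphism. For every $c>0$ there is $\delta>0$ with the following property. If $\sigma$ satisfies \eqref{support}, then the ball of radius $\delta$ around $Z$ has a continuous lift through $\sigma$, on which \eqref{support} holds with the constant $c/2$.
\end{theorem}

The extreme HN phases of a fixed object are continuous functions of $\sigma$. Autoequivalences act on $\Stab(\cD)$ by isometries of Bridgeland's metric. They commute with the \emph{rotations} $\sigma\mapsto\sigma^\theta$, where $\sigma^\theta$ has central charge $e^{-i\pi\theta}Z$ and $\cP^\theta(\phi)=\cP(\phi+\theta)$.

\section{Bounded $t$-structures on $\cD(Q,W)$.}

This section proves Theorem~\ref{mainA}. Fix a heart $\cA$. We first extend its truncation functors from $\cD$ to $\per\Gamma$. We use them to single out one lift of each object of $\cC$. Finally we turn the lift of $\pi\Gamma$ into an autoequivalence.

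\subsection{Truncation of perfect modules.}

\begin{lemma}\label{trunc}
For every $X\in\per\Gamma$ and $p\in\ZZ$ there is a triangle
$$
X_{\leq p}\longrightarrow X\longrightarrow X_{>p}\longrightarrow X_{\leq p}[1]
$$
in $\per\Gamma$ with $X_{>p}\in\cD_\cA^{\geq p+1}$ and $\Hom(X_{\leq p},\cD_\cA^{\geq p+1})=0$. For fixed $M\in\cD$ and $Y\in\per\Gamma$ we have
$$
\Hom(X_{\leq p},M)=0=\Hom(Y,X_{\leq p})\quad\text{for }p\ll0.
$$
\end{lemma}

\begin{proof}
Take $N$ as in \eqref{bounded}, and let $X'\to X\to X''$ be the standard truncation with $X'=\tau_{\leq p-N}X$. Then $X''\in\cD$ by Theorem~\ref{facts}(ii), and $\Hom(X',\cD_\cA^{\geq p+1})=0$ by \eqref{bounded}.

Let $X_{>p}$ be the $\cA$-truncation of $X''$ in degrees $>p$, and let $X_{\leq p}$ be the fibre of $X\to X_{>p}$. By the octahedral axiom, $X_{\leq p}$ is an extension of an object of $\cD_\cA^{\leq p}$ by $X'$. So it has no nonzero morphisms to $\cD_\cA^{\geq p+1}$, a category which contains $M$ for $p\ll0$. Moreover, the cohomology of $X_{\leq p}$ lies in degrees $\leq p+N$. As $Y$ is perfect, this gives $\Hom(Y,X_{\leq p})=0$ for $p\ll0$.
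\end{proof}

The morphism $X\to X_{>p}$ is universal among morphisms from $X$ to objects of $\cD_\cA^{\geq p+1}$. Hence the triangle is unique up to isomorphism.

\subsection{Adapted objects.}

\begin{definition}
Consider the full subcategories
\begin{align*}
\sL_\cA&=\{X\in\per\Gamma\mid\Hom(X,\cD_\cA^{\geq2})=0\},\\
\sR_\cA&=\{X\in\per\Gamma\mid\Hom(X,\cD_\cA^{\leq-1})=0\}.
\end{align*}
An object $X$ is \textbf{adapted} to $\cA$ if it lies in both. Equivalently, $\Hom(X,E[p])=0$ for all $E\in\cA$ and $p\neq-1,0$.
\end{definition}

Since $\Hom(\Gamma,E[p])=H^p(E)$, for any $\Phi\in G$ we have
\begin{equation}\label{criterion}
\Phi(\Gamma)\text{ is adapted to }\cA\iff\Phi^{-1}(\cA)\text{ is a tilt of }\cH.
\end{equation}

\begin{lemma}\label{compare}
Let $X\in\sL_\cA$ and $Y\in\sR_\cA$.
\begin{enumerate}[label=(\alph*)]
\item The map $\Hom(X,Y[j])\to\Hom_\cC(\pi X,\pi Y[j])$ is bijective for $j\leq0$ and injective for $j=1$.
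\item $\Hom(Y,X[j])=0$ for $j\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\leq0$. For $E\in\cD_\cA^{\geq2}$ the universal property gives $\Hom(X_{>p},E)=\Hom(X,E)=0$. Hence $X_{>p}\in\cD_\cA^{\leq1}$. Since $Y\in\sR_\cA$, it follows that
\begin{equation}\label{van1}
\Hom(Y,X_{>p}[j])=0\quad\text{for }j\geq2.
\end{equation}
Together with Lemma~\ref{trunc} this proves (b). By \eqref{CY}, we can rewrite \eqref{van1} as
\begin{equation}\label{van2}
\Hom(X_{>p},Y[j])=0\quad\text{for }j\leq1.
\end{equation}

Suppose that $f:X\to Y[j]$ becomes zero in $\cC$. Then $f$ factors through an object of $\cD$, so its restriction to $X_{\leq p}$ vanishes for $p\ll0$. Thus $f$ factors through $X_{>p}$, and $f=0$ if $j\leq1$.

Any morphism $\pi X\to\pi Y[j]$ is represented by a roof $X\leftarrow X'\to Y[j]$, where the cone of $X'\to X$ lies in $\cD$. For $p\ll0$ the map $X_{\leq p}\to X$ factors through $X'$, so we may take $X'=X_{\leq p}$. The obstruction to extending $X_{\leq p}\to Y[j]$ to $X$ lies in $\Hom(X_{>p},Y[j+1])$. It vanishes for $j\leq0$ by \eqref{van2}.
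\end{proof}

\begin{proposition}\label{lift}
The functor $\pi$ restricts to an equivalence from the category of objects adapted to $\cA$ onto $\cC$. If $Y\in\sR_\cA$, then the adapted lift of $\pi Y$ is $Y_{\leq1}$.
\end{proposition}

\begin{proof}
Full faithfulness is the case $j=0$ of Lemma~\ref{compare}(a).

Let $Y\in\sR_\cA$. The object $Y_{\leq1}$ lies in $\sL_\cA$ by construction, and it is an extension of $Y$ by $Y_{>1}[-1]$. For $E\in\cD_\cA^{\leq-1}$ we have
$$
\Hom(Y_{>1}[-1],E)^*\simeq\Hom(E,Y_{>1}[2])=0,
$$
because $Y_{>1}[2]\in\cD_\cA^{\geq0}$. Hence $Y_{\leq1}$ also lies in $\sR_\cA$, and it has the same image in $\cC$ as $Y$.

It remains to lift an arbitrary object $C\in\cC$ to $\sR_\cA$. By Theorem~\ref{facts}(iii), for any $k$ there is a cone $K$ of a morphism in $\add\Gamma$ with $\pi K\simeq C[k]$. We have $\Hom(K[-k],E)=0$ as soon as $H^{k-1}(E)=H^k(E)=0$. By \eqref{bounded}, this holds for all $E\in\cD_\cA^{\leq-1}$ when $k>N$. So $K[-k]$ is the required lift.
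\end{proof}

\noindent\emph{Remark:} For $\cA=\cH[1]$ the adapted objects are the two-term complexes, and Proposition~\ref{lift} is Amiot's description of a fundamental domain for $\cC$.

\subsection{Proof of Theorem \ref{mainA}.}
Let $T$ be adapted to $\cA$, with an isomorphism $\pi T\simeq\pi\Gamma$. Use it to identify $\REnd_\cC(\pi T)$ with $B=\REnd_\cC(\pi\Gamma)$.

\smallskip
\noindent\emph{Step 1: the functor.} Apply Lemma~\ref{compare} with $X=Y=T$. Since $H^1(B)=0$, we get $\Hom(T,T[j])=0$ for $j\geq1$ and $\Hom(T,T[j])\simeq H^j(B)$ for $j\leq0$. So $\pi$ identifies $\REnd(T)$ with $\tau_{\leq0}B$. The object $\Gamma$ is adapted to $\cH$, so in the same way $\pi$ identifies $\Gamma$ with $\tau_{\leq0}B$.

We obtain a quasi-isomorphism $\Gamma\to\REnd(T)$ compatible with the maps to $B$. By \ref{D1} it defines a fully faithful functor $\Phi:\per\Gamma\to\per\Gamma$ with $\Phi(\Gamma)=T$ and $\pi\Phi\simeq\pi$. In particular $\Phi(\cD)\subset\cD$.

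\smallskip
\noindent\emph{Step 2: $\Phi$ is an equivalence.} The right adjoint $\Psi=\RHom(T,-)$ maps $\cD$ to $\cD$, since $T$ is perfect. For $M\in\cD$ form the triangle
$$
\Phi\Psi(M)\longrightarrow M\longrightarrow M'\longrightarrow\Phi\Psi(M)[1].
$$
Then $M'$ lies in the right orthogonal $\cD'$ of $\Phi(\cD)$ in $\cD$. By \eqref{CY}, $\cD'$ is also the left orthogonal. So the triangle splits, and $\cD=\Phi(\cD)\oplus\cD'$.

Both $K_0(\cD)$ and $K_0(\Phi(\cD))$ are free of rank $n$, hence $K_0(\cD')=0$. Each $S_j$ is indecomposable and has nonzero class, so it lies in $\Phi(\cD)$. Therefore $\Phi(\cD)=\cD$.

The essential image of $\Phi$ is now a triangulated subcategory containing $\cD$. Any $X\in\per\Gamma$ is isomorphic to $\Phi(X)$ in $\cC$, so the two are joined by a roof whose cones lie in $\cD$. Thus $X$ is in the essential image. We conclude that $\Phi\in G$, and $\Phi^{-1}(\cA)$ is a tilt of $\cH$ by \eqref{criterion}.

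\smallskip
\noindent\emph{Step 3: uniqueness.} Suppose that $\Phi_1,\Phi_2\in G$ both have the required property. By \eqref{criterion} and Proposition~\ref{lift}, $\Phi_1(\Gamma)\simeq\Phi_2(\Gamma)$. So $\Theta=\Phi_2^{-1}\Phi_1$ satisfies $\Theta(\Gamma)\simeq\Gamma$.

Choose an isomorphism $\pi\Theta\simeq\pi$. By Proposition~\ref{lift} for $\cH$, its value at $\Gamma$ lifts to an isomorphism $\Theta(\Gamma)\to\Gamma$. With this identification, $\Theta$ is given by an endomorphism $f$ of the dg algebra $\Gamma$ whose composition with $\Gamma\to B$ is homotopic to $\Gamma\to B$. As $\Gamma\simeq\tau_{\leq0}B$, property \ref{D2} shows that $f$ is homotopic to the identity. Hence $\Phi_1\simeq\Phi_2$. \qed

\section{Space of stability conditions on $\cD(Q,W)$.}

A stability condition lies in $U$ exactly when its heart is a tilt of $\cH$. So part (a) of Theorem~\ref{mainB} is a special case of Theorem~\ref{mainA}. The main task of this section is to find the central charges of the points of $U^\circ$.

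\subsection{Central charges of nearby stability conditions.}
The condition defining $U^\circ$ need only be checked on the simple modules, so $U^\circ$ is open. The next lemma goes back to \cite{B17}.

\begin{lemma}\label{nearby}
Let $\sigma\in U^\circ$ have central charge $v+ix$. Then $\cP(0)$ is the category of $x$-semistable modules. The heart of $\sigma$ is the tilt of $\cH$ at the torsion pair
\begin{align*}
\sT_x&=\{M\mid x(N)>0\text{ for all nonzero quotients $N$ of }M\},\\
\sF_x&=\{M\mid x(N)\leq0\text{ for all submodules $N$ of }M\}.
\end{align*}
\end{lemma}

\begin{proof}
The heart $\cP(0,1]$ is the tilt at $\sT=\cH\cap\cP(0,1)$ and $\sF=\cH\cap\cP(-1,0]$. The function $x$ is positive on nonzero objects of $\sT$ and non-positive on $\sF$. Hence $\sT\subset\sT_x$ and $\sF\subset\sF_x$. Both inclusions are equalities, because $\Hom(\sT_x,\sF_x)=0$.

The heart $\cP[0,1)$ is also a tilt of $\cH$. So an object of $\cP(0)=\cP[0,1)\cap\cP(-1,0]$ has cohomology only in degree $0$. It lies in $\sF_x$ and $x$ vanishes on it, so it is $x$-semistable.

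Conversely, let $M$ be $x$-semistable. Then $M\in\sF_x\subset\cP(-1,0]$. As $x(M)=0$, all HN factors of $M$ have phase $0$.
\end{proof}

We also recall why a deformation of the real part of $Z$ does not move the heart.

\begin{lemma}\label{sameheart}
Along a path in $\Stab(\cD)$ on which $x=\im Z$ is constant, the heart $\cP(0,1]$ is constant.
\end{lemma}

\begin{proof}
It suffices to compare two points whose slicings $\cP,\cP'$ are at distance less than $1/2$. Let $E\in\cP(0,1]$.

Let $E'\to E\to E''$ be the triangle with $E'\in\cP'(1,\frac32)$ and $E''\in\cP'(-\infty,1]$. Then $E'\in\cP(\frac12,2)$. It is also an extension of $E$ by $E''[-1]\in\cP(-\infty,\frac12)$. So $E'\in\cP(\frac12,1]$ and $x(E')\geq0$. But $x$ is negative on nonzero objects of $\cP'(1,\frac32)$, so $E'=0$.

In the same way, the part of $E$ lying in $\cP'(-\frac12,0]$ belongs to $\cP(0,\frac12)$, and the sign of $x$ forces it to vanish. Thus $\cP(0,1]\subset\cP'(0,1]$, and nested hearts coincide.
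\end{proof}

\begin{proposition}\label{cell}
The central charge is a biholomorphism $U^\circ\to\Omega^\circ$.
\end{proposition}

\begin{proof}
The map is a local biholomorphism on $U^\circ$. It is injective, since by Lemma~\ref{nearby} the heart is determined by $x$.

Let $\sigma\in U^\circ$ have central charge $v+ix$. By Theorem~\ref{deform}, for all $x'$ near $x$ there is a point of $U^\circ$ with central charge $v+ix'$, and these points satisfy \eqref{support} with a common constant $c$. An $x'$-semistable module $M$ has phase $0$ there, so $v(M)\geq c\dim M$. Hence the image lies in $\Omega^\circ$.

\smallskip
Conversely, let $v$ be positive at $x$. Put $u=(1,\dots,1)$, so that $u(M)=\dim M$, and consider the segment
$$
Z_s=v_s+ix,\qquad v_s=(1-s)u+sv,\qquad 0\leq s\leq1.
$$
The numbers $Z_0(S_j)$ lie in the right half-plane. So there is a stability condition $\sigma_0=(Z_0,\cP_0)$ with $\cP_0(-\frac12,\frac12)=\cH$, and it satisfies \eqref{support} with constant $1$. Let $\cA=\cP_0(0,1]$. We claim that there is a constant $C$, independent of $s$, such that
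\begin{equation}\label{uniform}
\|E\|\leq C|Z_s(E)|
\end{equation}
whenever $(Z_s,\cA)$ defines a stability condition and $E\in\cA$ is semistable for it.

For $|\phi|<\frac12$, the objects of $\cP_0(\phi)$ are modules semistable for $x-\tan(\pi\phi)u$. Both $u$ and $v$ are positive at $x$. Hence there are $c>0$ and $0<\epsilon<\frac12$ such that
$$
v_s(M)\geq c\|M\|\quad\text{for all }M\in\cP_0[-\epsilon,\epsilon]\text{ and }0\leq s\leq1.
$$
The HN filtration of $E$ \emph{with respect to $\sigma_0$} splits it into three pieces in $\cA$: a subobject $E^+\in\cP_0[1-\epsilon,1]$, a middle part $E^0\in\cP_0(\epsilon,1-\epsilon)$, and a quotient $E^-\in\cP_0(0,\epsilon]$. They satisfy
$$
v_s(E^+)\leq-c\|E^+\|,\qquad v_s(E^-)\geq c\|E^-\|,\qquad
\|E^0\|\leq\frac{x(E^0)}{\sin\pi\epsilon}\leq\frac{x(E)}{\sin\pi\epsilon}.
$$

Now we use that $E$ is $Z_s$-semistable. If $E^+\neq0$, its $Z_s$-phase is greater than $\frac12$. If $E^-\neq0$, its $Z_s$-phase is less than $\frac12$. A subobject of a semistable object cannot have larger phase than a quotient, so at least one of $E^+$ and $E^-$ is zero. There is therefore no cancellation between them:
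$$
c\big(\|E^+\|+\|E^-\|\big)\leq|v_s(E^+)+v_s(E^-)|\leq|v_s(E)|+|v_s(E^0)|.
$$
The last term is at most a constant times $\|E^0\|$, hence at most a constant times $x(E)$. This proves \eqref{uniform}.

\smallskip
By Lemma~\ref{sameheart}, any lift of an initial part of the segment that starts at $\sigma_0$ has constant heart $\cA$. By \eqref{uniform} and Theorem~\ref{deform}, such a lift can be prolonged by a step of fixed length. So the whole segment lifts, and we get $\sigma_1=(v+ix,\cP_1)$ with heart $\cA$. In particular $\sigma_1\in U$.

Finally,
$$
\cP_1(1)=\{E\in\cA\mid x(E)=0\}=\cP_0(1)\subset\cH[1].
$$
These objects have no nonzero morphisms to modules. So no module has an HN factor of phase $1$ for $\sigma_1$, and $\sigma_1\in U^\circ$.
\end{proof}

\subsection{Proof of Theorem \ref{mainB}.}
Looking at the HN phases of the simple modules, we see that
\begin{equation}\label{rotate}
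\sigma\in U\iff\sigma^\theta\in U^\circ\text{ for all sufficiently small }\theta>0.
\end{equation}
So the central charge maps $U$ injectively to $\Omega$.

Let $Z\in\Omega$. For small $\theta>0$, Proposition~\ref{cell} gives $\tau_\theta\in U^\circ$ with central charge $e^{-i\pi\theta}Z$, depending continuously on $\theta$. The family $(\tau_\theta)^{-\theta}$ has constant central charge $Z$, so it is constant. Its value lies in $U$ by \eqref{rotate}. This proves (b).

By (a) and \eqref{rotate}, the rotations of the open sets $\Phi(U^\circ)$ cover $\Stab(\cD)$. Each of them is disjoint from its translates by nontrivial elements of $G$, so the quotient map is a covering with group $G$. Since $G$ acts by isometries, the orbits are closed and the quotient is Hausdorff.

Every point of the quotient is the endpoint of a short rotation path that otherwise lies in the image of $U^\circ$. As $U^\circ\simeq\Omega^\circ$ is connected, this image is dense and the quotient is connected. This proves (c). \qed

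\subsection{Crossing the boundary of the fundamental domain.}
For $\sigma\in\Stab(\cD)$ and $\theta\in\RR$, let $\Phi^\theta\in G$ be the unique element with $\sigma^\theta\in\Phi^\theta(U)$, and put $\Gamma^\theta=\Phi^\theta(\Gamma)$. This is the lift of $\pi\Gamma$ adapted to $\cP(\theta,\theta+1]$. In other words,
\begin{equation}\label{window}
\Hom(\Gamma^\theta,\cP(\phi))=0\quad\text{unless}\quad\theta-1<\phi\leq\theta+1.
\end{equation}
For $X\in\per\Gamma$, write $X\to q_\phi X$ for the universal morphism to $\cP(-\infty,\phi]$, which exists by Lemma~\ref{trunc}.

\begin{lemma}\label{discrete}
The function $\theta\mapsto\Phi^\theta$ is locally constant outside a closed discrete subset of $\RR$.
\end{lemma}

\begin{proof}
Let $a\leq\theta\leq b$. By \eqref{window}, $\Gamma^a$ lies in $\sR_\cA$ for $\cA=\cP(\theta,\theta+1]$. So Proposition~\ref{lift} gives a triangle
\begin{equation}\label{step}
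\Gamma^\theta\longrightarrow\Gamma^a\longrightarrow q_{\theta-1}\Gamma^a\longrightarrow\Gamma^\theta[1].
\end{equation}
Here $q_{\theta-1}\Gamma^a=q_{\theta-1}N$ for the fixed object $N=q_{b-1}\Gamma^a$ of $\cD$. It changes only when $\theta-1$ passes one of the finitely many HN phases of $N$. By Step 3 in the proof of Theorem~\ref{mainA}, $\Gamma^\theta$ determines $\Phi^\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{king}]
Suppose $\Phi^{\theta'}=\Phi$ for all $\theta'$ near $\theta$. Then $\Phi(\cH)\subset\cP(\theta'-1,\theta'+1]$ for all such $\theta'$, so $\Phi^{-1}\sigma^\theta\in U^\circ$. Now apply Lemma~\ref{nearby}.
\end{proof}

For $\sigma\in U$, let $\Phi_\sigma$ be the value of $\Phi^{-\epsilon}$ for small $\epsilon>0$. Let $\Stab^\circ$ be the component containing $U$, and $G^\circ\subset G$ its stabilizer.

\begin{proposition}\label{gluing}
\begin{enumerate}[label=(\alph*)]
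\item Let $\sigma\in U$, and let $I_j^+$ be the HN factor of phase $1$ of the injective module $I_j$ (possibly zero). There are triangles
$$
\Gamma_j\longrightarrow\Phi_\sigma(\Gamma_j)\longrightarrow I_j^+[-2]\longrightarrow\Gamma_j[1].
$$
Hence $\Phi_\sigma^{-1}$ acts on $K_0(\cD)$ by $\gamma\mapsto\gamma+\sum_j\chi(I_j^+,\gamma)[S_j]$, where $\chi$ is the Euler form.
\item The group $G^\circ$ is generated by the elements $\Phi_\sigma$ with $\sigma\in U$. The set of components of $\Stab(\cD)$ is $G/G^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $a=-\epsilon$ and $\theta=0$ in \eqref{step}, one summand at a time. We get triangles $\Gamma_j\to\Phi_\sigma(\Gamma_j)\to N_j$ with $N_j\in\cP(-\infty,-1]$. By \eqref{window}, used for all small $\epsilon$, the object $\Phi_\sigma(\Gamma_j)$ maps nontrivially to $\cP(\phi)$ only for $-1\leq\phi<1$. Hence $N_j\in\cP(-1)$, and for $E\in\cP(1)$ we have $\Hom(\Gamma_j,E)\simeq\Hom(N_j,E[1])$. Since $\cP(1)\subset\cD_\cH^{\leq0}$, duality gives
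$$
\Hom(E,N_j[2])\simeq\Hom(\Gamma_j,E)^*\simeq\Hom(E,I_j)\simeq\Hom(E,I_j^+).
$$
So $N_j[2]\simeq I_j^+$ by the Yoneda lemma. For the last statement, note that the coefficient of $[S_j]$ in $\Phi_\sigma^{-1}\gamma$ is $\chi(\Phi_\sigma(\Gamma_j),\gamma)$.

(b) Let $G'$ be the subgroup generated by the $\Phi_\sigma$. Clearly $G'\subset G^\circ$. For any stability condition, each jump of the function $\Phi^\theta$ multiplies it on the right by some $\Phi_\tau^{\pm1}$ with $\tau\in U$. By Lemma~\ref{discrete}, the set $G'U$ is therefore invariant under rotations. By \eqref{rotate} it is the union of the rotations of $G'U^\circ$, so it is open. Its complement is a union of its translates, so it is also closed. Thus $G'U=\Stab^\circ$ and $G'=G^\circ$. The last claim follows from Theorem~\ref{mainB}(c).
\end{proof}

\noindent\emph{Remark:} If $\cP(1)$ consists of the direct sums of copies of one spherical module $M$, the triangle in (a) is the one defining $\Tw_M(\Gamma_j)$, and $\Phi_\sigma=\Tw_M$.

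\section{Stability conditions for quivers $Q_{\TT,m}$.}

In this section we prove Theorem~\ref{mainC} and Proposition~\ref{torus}. The quiver $Q_{\TT,m}$ has $m$ vertices on each edge of $\TT$ and $\binom m2$ vertices inside each triangle, and each of its arrows lies in one triangle. There are $3(2g-2+d)$ edges and $2(2g-2+d)$ triangles, which gives $n=m(m+2)(2g-2+d)$.

\subsection{Finiteness of the Jacobian algebra.}
Goncharov and Shen proved that for our surfaces the Donaldson--Thomas transformation is a cluster transformation \cite{GS18}. Equivalently, $Q_{\TT,m}$ has a reddening sequence. Every non-degenerate potential on a quiver with a reddening sequence is Jacobi-finite \cite{BDP14,KD20}. This proves Theorem~\ref{mainC}(a). Non-degenerate potentials exist whenever $\kk$ is uncountable \cite{DWZ08}.

\subsection{The lamination of a stability condition.}
For $\sigma\in\Phi(U)$ put $x_j(\sigma)=\im Z(\Phi(S_j))$. These $G$-invariant functions are the coordinates of the projection in Theorem~\ref{mainC}(b). They take all values in $\RR^n$, because $(1,\dots,1)+ix\in\Omega^\circ$ for every $x$.

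The quivers of different triangulations are related by mutations \cite{FG06}. So part (b) follows from the next proposition, whose formula is the tropical form of the mutation rule for $\mathcal X$-coordinates. We write $\varepsilon_{jk}$ for the number of arrows $j\to k$ minus the number of arrows $k\to j$.

\begin{proposition}
Let $(Q,W)$ be non-degenerate and Jacobi-finite. Let $x_j'$ be the functions defined in the same way by its mutation at a vertex $k$. Then
$$
x_k'=-x_k,\qquad x_j'=x_j-\varepsilon_{jk}\max\big(0,-\operatorname{sgn}(\varepsilon_{jk})x_k\big)\quad\text{for }j\neq k.
$$
\end{proposition}

\begin{proof}
Keller and Yang give two equivalences between the perfect categories of the two Ginzburg algebras, which differ by $\Tw_{S_k}\in G$; see \cite{KY11,K12}. They identify the subcategories $\cD$ and the groups $G$, so either one can be used to compute the $x'_j$.

They take the new standard heart to hearts $\cH^+$ and $\cH^-$. Here $\cH^+$ is the tilt of $\cH$ with torsion-free class $\add S_k$, and $\cH^-[1]$ is the tilt with torsion class $\add S_k$. The simple objects of $\cH^\pm$ have the classes
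\begin{equation}\label{classes}
-[S_k],\qquad[S_j]+\max(0,\pm\varepsilon_{jk})[S_k]\quad(j\neq k).
\end{equation}

We may assume that $\sigma\in U$. Its heart $\cA$ is the tilt at a torsion pair $(\sT,\sF)$, and the simple module $S_k$ lies in $\sF$ or in $\sT$. If $S_k\in\sF$, then $x_k\leq0$ and
$$
\cD_{\cH^+}^{\leq-1}\subset\cD_\cH^{\leq-1}\subset\cD_\cA^{\leq0}\subset\cD_{\cH^+}^{\leq0}.
$$
If $S_k\in\sT$, then $x_k\geq0$ and
$$
\cD_{\cH^-}^{\leq-1}\subset\cD_\cA^{\leq0}\subset\cD_\cH^{\leq0}\subset\cD_{\cH^-}^{\leq0}.
$$
So $\cA$ is a tilt of $\cH^+$ in the first case and of $\cH^-$ in the second. The numbers $x_j'$ are the values of $\im Z$ on the corresponding classes \eqref{classes}, which gives the formula.
\end{proof}

\subsection{Stability conditions with dense phases.}

\begin{proposition}\label{dense}
Let $(Q,W)$ be Jacobi-finite. Suppose that $Q$ has a full subquiver $L$ that is the disjoint union of two Kronecker quivers $L_+$ and $L_-$, each with at least three arrows. Then there is a nonempty open set of stability conditions whose semistable objects have phases dense in $\RR$.
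\end{proposition}

\begin{proof}
Every representation of $L$ is a $J$-module. Define $Z=v+ix$ on the simple modules of $L_\pm$ by
$$
Z(S_{\mathrm{source}})=e^{\pm i\pi/4}(t+i),\qquad Z(S_{\mathrm{sink}})=e^{\pm i\pi/4}(t-i),\qquad t>0.
$$
The $r$-Kronecker quiver has slope semistable representations of every dimension vector $(a,b)$ with $a^2+b^2<rab$ \cite{Sc92,Ki94}. For small $t$ their phases are dense in a neighbourhood of $[0,\frac12]$ in the case of $L_+$, and in a neighbourhood of $[-\frac12,0]$ in the case of $L_-$. Fix such a $t$.

At the vertices $j\notin L$, choose $v_j$ arbitrarily and choose
$$
x_j>\dim J\cdot\max_{l\in L}|x_l|.
$$
A module not supported on $L$ contains a nonzero quotient of an indecomposable projective module at a vertex outside $L$. Every $x'$ near $x$ is positive on this submodule. So all $x'$-semistable modules, and all modules in $\sF_x$, are supported on $L$.

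Hence an $x'$-semistable module is a direct sum of $x'$-semistable representations $M_\pm$ of $L_\pm$. For $x'$ close to $x$ they satisfy
$$
\frac{v(M_\pm)}{\sqrt2}=\operatorname{Re}\Big(e^{\mp i\pi/4}(v+ix')(M_\pm)\Big)\geq\frac t2\dim M_\pm.
$$
Thus $Z\in\Omega^\circ$. Let $\sigma\in U^\circ$ be the corresponding stability condition, with heart $\cA=\langle\sF_x[1],\sT_x\rangle$.

Let $\cD_L\subset\cD$ be generated by the simple modules of $L$. It is the product of the categories generated by $L_+$ and by $L_-$. Slope stability on each factor defines a stability condition on $\cD_L$, whose heart is $\cA\cap\cD_L$. Since $\sF_x$ is supported on $L$, the coefficients of $[E]$ at the vertices outside $L$ are non-negative for $E\in\cA$. They all vanish exactly when $E\in\cD_L$. So $\cA\cap\cD_L$ is a Serre subcategory of $\cA$, and its semistable objects are $\sigma$-semistable.

The phases of $\sigma$ are therefore dense in $[-\frac12,\frac12]$, and so in $\RR$. All the conditions we have used persist under small perturbations of $Z$.
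\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}(c)]
A spanning tree of the dual graph of $\TT$ has $F\geq18$ vertices, each of valence at most $3$. Deleting a suitable edge leaves two trees with at least $(F-1)/3>5$ vertices each. So $\TT$ contains two triangulated octagons with no triangle in common. The vertices of $Q_{\TT,m}$ interior to these octagons span two full subquivers with no arrows between them.

Each subquiver is mutation equivalent to the mutable part of the quiver of the Grassmannian $Gr(m+1,4m+4)$ \cite{F20}. For $m\geq2$ this mutation class is infinite \cite{FST08}, so it contains a quiver with a triple or higher arrow. Mutations inside one subquiver do not change the other and create no arrows between the two. Hence some mutation of $(Q_{\TT,m},W)$ satisfies the hypothesis of Proposition~\ref{dense}, and its category is equivalent to $\cD$ \cite{KY11}.

If a heart $\cP(\theta,\theta+1]$ has finite length, then it has $n$ simple objects. No semistable object then has a phase strictly between $\theta$ and the smallest of their phases. This contradicts density.
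\end{proof}

\subsection{The once-punctured torus.}
This surface lies outside the range of Theorem~\ref{mainC}. Its quiver has three vertices and the arrows $a_1,a_2:1\to2$, $b_1,b_2:2\to3$ and $c_1,c_2:3\to1$. Composing paths from right to left, the potential of \cite{L09} is
$$
W=c_1b_1a_1+c_2b_2a_2-c_2b_1a_2c_1b_2a_1.
$$
It is Jacobi-finite \cite{La12}.

\begin{proof}[Proof of Proposition \ref{torus}]
Exchanging the subscripts $1$ and $2$ on the arrows preserves $W$. This defines an autoequivalence $\iota$ that fixes every simple module. It acts trivially on central charges, so its fixed locus in $\Stab(\cD)$ is open and closed. It fixes the stability conditions with heart $\cH$. Hence it fixes $\Stab^\circ$ pointwise.

Let $M$ be the module of dimension $(1,1,1)$ on which $a_1$ and $b_2$ act by $1$ and the other arrows by $0$. Its endomorphisms are scalars. In a first-order deformation of $M$ the quintic terms of the relations vanish. The quadratic terms $b_1a_1$, $b_2a_2$, $c_2b_2$ and $a_1c_1$ then force $b_1,a_2,c_2,c_1$ to remain zero, and changes of $a_1,b_2$ are absorbed by rescaling. So $\Ext^1(M,M)=0$, and $M$ is spherical by \eqref{CY}. The module $M'=\iota(M)$ is spherical as well, and is not isomorphic to $M$.

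Suppose that $\Tw_M^k\in G^\circ$ for some $k>0$. For $\sigma\in U$ we then have
$$
\Tw_M^k\sigma=\iota\Tw_M^k\sigma=\Tw_{M'}^k\sigma.
$$
The group $G$ acts freely, so $\Tw_M^k\simeq\Tw_{M'}^k$, and $\Tw_{M'}^k(M)\simeq M[-2k]$.

The cone of the natural morphism $M\to\Tw_{M'}^k(M)$ lies in the triangulated category generated by $M'$. Since $\add M'$ is closed under kernels, cokernels and extensions, all cohomology modules of this cone lie in $\add M'$. But its cohomology in degree $2k$ is $M$, a contradiction.

So the cosets $\Tw_M^kG^\circ$, $k\in\ZZ$, are distinct, and they label distinct components.
\end{proof}

\end{document}
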